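\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\providecommand{\keywords}[1]{\textbf{\textit{Keywords---}} #1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv*}{Convention}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\ka}{\kappa}
\title{Polynomial Identities in Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Two algebras of $n\times n$ matrices over an infinite field which have the same polynomial identities up to degree $16n^5$ have the same identities in every degree. In characteristic zero we also prove a polynomial bound for Grassmann envelopes of finite dimensional superalgebras, which by Kemer's theorem realize the identities of all p.i.\ algebras. We deduce that deciding PI-equivalence is PSPACE-complete.
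\end{abstract}
\keywords{Polynomial identities, degree bounds, PI-equivalence, verbally prime algebras, Grassmann envelope}

\section{Introduction}
\subsection{Identities and Trace Identities}
Let $F$ be an infinite field. Our algebras are associative and need not have a unit. We write $\Id(A)$ for the ideal of polynomial identities of~$A$, and we call $A$ and $B$ PI-equivalent if $\Id(A)=\Id(B)$.

Let $E=E_0\oplus E_1$ be the infinite Grassmann algebra. The Grassmann envelope of a superalgebra $A=A_0\oplus A_1$ is
$$E(A)=A_0\otimes E_0+A_1\otimes E_1.$$
Kemer~\cite{K} proved that in characteristic zero every p.i.\ algebra is PI-equivalent to the envelope of a finite dimensional superalgebra. The simple superalgebras give the verbally prime algebras $M_n(F)$, $M_{k,\ell}$ and $M_n(E)$.

Once a trace is allowed, the identities of these algebras are controlled by a small and explicit degree. In characteristic zero the mixed trace identities of $M_n(F)$ follow from those of degree~$n$, by Razmyslov~\cite{Ra74} and Procesi~\cite{P}. For $M_{k,\ell}$ the degree is $k\ell+k+\ell$, by Razmyslov~\cite{Ra85} and Berele~\cite{B88}. In~\cite{B14} Berele obtained the degree $\frac12n(n+3)$ for the $J$-trace identities of $M(n,n)$, and with it a description of the queer trace identities of $M_n(E)$.

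Far less is known about ordinary identities. Kemer's theory shows that $\Id(A)$ is finitely generated in characteristic zero, but no explicit basis is known even for $M_3(F)$. In positive characteristic T-ideals need not be finitely generated at all. See~\cite{D} for a survey.

\subsection{Degree Bounds}
Suppose that we want to know whether $B$ satisfies all the identities of~$A$. Up to what degree must we check? We show that a polynomial bound suffices, for arbitrary finite dimensional algebras and in every characteristic.

\begin{thmA}
Let $A$ be a subalgebra of $M_n(F)$ and let $B$ be a finite dimensional algebra. Let $s\ge1$ be such that the radical $J$ of $\overline F\otimes B$ satisfies $J^{s+1}=0$. If $B$ satisfies the identities of $A$ of degree at most $16s^2n(n+1)^2$, then it satisfies all the identities of~$A$.

In particular, two subalgebras of $M_n(F)$ with the same identities of degree at most $16n^5$ are PI-equivalent.
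\end{thmA}

An algebra of dimension $d$ embeds in $M_{d+1}(F)$, so the bound is also polynomial in the dimension. Theorem~\ref{thm:low} shows that $16n^5$ cannot be replaced by anything smaller than quadratic.

The second result covers the verbally prime algebras, and indeed every p.i.\ algebra presented in Kemer's form.

\begin{thmB}
Let $F$ have characteristic zero and let $A$ and $B$ be superalgebras of dimension at most~$d$. If $E(B)$ satisfies the identities of $E(A)$ of degree at most $(4d)^{20}$, then it satisfies all the identities of $E(A)$.
\end{thmB}

These bounds determine the complexity of comparing two algebras by their identities.

\begin{thmC}
The problem of deciding whether two finite dimensional $\bbq$-algebras, given by structure constants, are PI-equivalent is PSPACE-complete. So is the same problem for the Grassmann envelopes of two finite dimensional superalgebras.
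\end{thmC}

We do not prove that $\Id(A)$ is \emph{generated} in polynomial degree, which would be the full analogue of the theorems on trace identities. Our bound depends on the radical of the algebra being tested, and we have not been able to remove that dependence, even for $A=M_n(F)$.

\subsection{Idempotents and Commuting Variables}
Here is the idea of the proof. Suppose an identity of $A$, of unknown degree, fails in~$B$. Only $s$ of its letters can receive radical values in a non-zero term. Treating the other letters as constants, we get a relation of degree at most $s$ which holds in $A$ for every choice of a suitable system of matrix units. We then manufacture those matrix units from a few new variables. No single polynomial will do this for every substitution, but a linear combination of such constructions will. The coefficients of the combination are read off from a commutative polynomial of small degree.

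Turning a commutative polynomial into a noncommutative one, so as to control eigenvalues, is the device behind Formanek's central polynomial~\cite{F}. Sorting substitutions into semisimple and radical ones is basic to Kemer's theory. Belov-Kanel, Rowen and Vishne~\cite{BRV1,BRV2} attach quivers to finite dimensional algebras and modify polynomials to force substitutions into prescribed blocks. The closest work on comparing T-ideals that we know is that of Aljadeff and Karasik~\cite{AK}, who recover a minimal semisimple part from the identities, and of Zheng and Zhu~\cite{ZZ}, who study inclusions among products of verbally prime T-ideals. We know of no earlier polynomial bound for arbitrary algebras.

For finite algebraic systems the corresponding quantity is the equational complexity of McNulty, Sz\'ekely and Willard~\cite{MSW}. Kozik~\cite{Ko} showed that in that setting it can be doubly exponential.

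Section~2 contains the construction. In section~3 we prove Theorems~A and~B, and in section~4 we prove Theorem~C.

\section{Identities with Matrix Units}
\begin{conv*}
In this section $F$ is algebraically closed, and we treat two cases together. In the ungraded case the characteristic is arbitrary, and all elements and variables are even. In the graded case the characteristic is zero, each variable has a parity, and all substitutions, homomorphisms and identities are graded.

The algebras $A$ and $B$ are finite dimensional. We fix a unital algebra $\tilde A=A+F1$ and an integer $\nu\ge1$ such that, for every $u\in\tilde A$, each root of the minimal polynomial of $u$ has multiplicity at most~$\nu$.
\end{conv*}

\subsection{Path Polynomials}
By the Wedderburn--Malcev theorem and its graded version, see~\cite[Chapter~3]{GZ}, we have $B=S\oplus J$. Here $J$ is the radical and $S=S_1\times\cdots\times S_r$ is a product of (graded) simple algebras. Each $S_a$ contains homogeneous matrix units $e^a_{ij}$, $1\le i,j\le n_a$. Either these span $S_a$, or else they are even and $S_a=M_{n_a}(F)\otimes F[c]$ with $c$ odd and $c^2=1$. In the second case we call $a$ \emph{queer} and let $c_a=e^a_{11}\otimes c$.

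Let $S'\subseteq S$ be the span of all the matrix units. Adjoin a unit to $B$, and put $n_0=1$ and $e^0_{11}=1-1_S$. We write $e_a=e^a_{11}$ for $a=0,\ldots,r$.

An \emph{arrow} is a variable which has a source and a target in $\{0,\ldots,r\}$. A \emph{path polynomial} is a linear combination of words
$$\gamma_0y_1\gamma_1\cdots y_k\gamma_k,\qquad k\ge1,$$
in which the $y_i$ are arrows and the target of each is the source of the next. Each $\gamma_i$ is either empty or equal to $c_a$, where $a$ is the vertex at that place in the path and is queer. The degree of the word is~$k$.

To evaluate a path polynomial in $A$, choose a homomorphism $\phi:S\to A$ and put $\phi(e_0)=1-\phi(1_S)$. Replace each $c_a$ by $\phi(c_a)$, and each arrow from $a$ to $b$ by an element of $\phi(e_a)A\phi(e_b)$. A path polynomial which vanishes for all these choices is an \emph{$S$-identity} of~$A$. Since $F$ is infinite, the multihomogeneous components of an $S$-identity are again $S$-identities.

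\begin{defn}
An \emph{$S$-witness} is an $S$-identity of $A$ which is multihomogeneous in the arrows and which has a non-zero evaluation in $B$ with $\phi$ the inclusion. An \emph{$S'$-witness} is defined in the same way, using homomorphisms from $S'$ and path polynomials in which no $c_a$ occurs.
\end{defn}

\begin{lem}\label{lem:wit}
Let $J^{s+1}=0$ with $s\ge1$. If some identity of $A$ fails in $B$, then there is an $S$-witness of degree at most~$s$.
\end{lem}
\begin{proof}
Choose a multihomogeneous identity $f(x_1,\ldots,x_m)$ of $A$ and homogeneous elements $\sigma_\ell\in S$, $\rho_\ell\in J$ such that
$$f(\sigma_1+\rho_1,\ldots,\sigma_m+\rho_m)\ne0.$$
For each $\ell$ and all pairs $(a,i)$ and $(b,j)$, take an arrow $y_{\ell;ai,bj}$ from $a$ to $b$ with the parity of $e^a_{1i}x_\ell e^b_{j1}$. Let
$$Y_\ell=\sum e^a_{i1}\,y_{\ell;ai,bj}\,e^b_{1j},$$
and expand the expression
\begin{equation}\label{eq:loc}
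e^a_{1i}\,f(\sigma_1+Y_1,\ldots,\sigma_m+Y_m)\,e^b_{j1}.
\end{equation}
Every factor which stands before, between or after the arrows lies in some $e_{a'}(S+F1)e_{b'}$. This space is zero if $a'\ne b'$. Otherwise it is spanned by $e_{a'}$, together with $c_{a'}$ if $a'$ is queer. So \eqref{eq:loc} has the form $g^0+g$, with $g^0\in e_aSe_b$ and $g$ a path polynomial.

Every evaluation of \eqref{eq:loc} in $A$ is zero, because $f$ is an identity. Setting the arrows equal to zero shows that $\phi(g^0)=0$ for every~$\phi$. Hence $g$ is an $S$-identity.

Now evaluate in $B$ with $y_{\ell;ai,bj}=e^a_{1i}\rho_\ell e^b_{j1}$. Then $Y_\ell=\rho_\ell$, and so \eqref{eq:loc} is non-zero for some $(a,i)$ and $(b,j)$. The arrows have values in $J$, so the components of $g$ of degree greater than $s$ vanish. Thus if $g^0=0$, some component of $g$ of degree at most $s$ is a witness.

If $g^0\ne0$, it is a non-zero homogeneous element of $S_a$ which is killed by every~$\phi$. Then $\phi(e_a)=0$ for every $\phi$, and a single even arrow from $a$ to $a$ is a witness.
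\end{proof}

\subsection{Slots}
We will use noncommutative polynomials $G$ whose monomials have blank places, called \emph{slots}. Each slot belongs to a class $\ka$, and every monomial of $G$ has the same number $K_\ka$ of slots of class~$\ka$. A slot can be filled by any polynomial in $F[t]$, according to a rule which is linear in that polynomial. We write $G(\psi)$ for the result of filling every slot of class $\ka$ by~$\psi_\ka$.

In each monomial, number the slots of each class from left to right, and attach a commuting variable $t_{\ka,i}$ to the $i^{th}$ slot of class~$\ka$. For a monomial $\Phi=\prod t_{\ka,i}^{d_{\ka,i}}$, let $G[\Phi]$ be the result of filling the slot $(\ka,i)$ by $t^{d_{\ka,i}}$. Extend this linearly to all polynomials~$\Phi$. Then
\begin{equation}\label{eq:diag}
G\Bigl[\prod_{\ka,i}\psi_\ka(t_{\ka,i})\Bigr]=G(\psi).
\end{equation}

In our applications each evaluation of the variables gives an element $u_\ka$ for each class, and the value of a slot of class $\ka$ filled by $\psi$ depends only on $\psi(u_\ka)$. So the value of $G[\Phi]$ depends only on the image $\overline\Phi$ of $\Phi$ in
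$$\bigotimes_\ka F[u_\ka]^{\otimes K_\ka}.$$

Let $P^\ka_\lm\in F[u_\ka]$ be the spectral idempotent of the eigenvalue~$\lm$. For a set $\Sigma$ of eigenvalues let $P^\ka_\Sigma=\sum_{\lm\in\Sigma}P^\ka_\lm$. An assignment $\mu=(\mu_{\ka,i})$ of eigenvalues to the slots will be called \emph{live} if
$$\overline\Phi_\mu=\overline\Phi\cdot\bigotimes_{\ka,i}P^\ka_{\mu_{\ka,i}}\ne0.$$
We write $\Sigma_\ka(\mu)$ for the set of eigenvalues which $\mu$ assigns to the slots of class~$\ka$.

\begin{lem}\label{lem:slot}
Let $\Phi$ be symmetric in the variables of each class. Then the value of $G[\Phi]$ is a linear combination of values of polynomials $G(\psi)$, for each of which there is a live $\mu$ with
$$\psi_\ka(u_\ka)\in F[u_\ka]P^\ka_{\Sigma_\ka(\mu)}\quad\text{for all }\ka.$$
\end{lem}
\begin{proof}
We have $\overline\Phi=\sum_\mu\overline\Phi_\mu$. Collect the terms for which the sets $\Sigma_\ka(\mu)$ have given values~$\Sigma_\ka$. Their sum is invariant under permutations of the slots of each class, and it lies in $\bigotimes_\ka V_\ka^{\otimes K_\ka}$, where $V_\ka=F[u_\ka]P^\ka_{\Sigma_\ka}$.

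Over an infinite field the symmetric tensors in $V^{\otimes K}$ are spanned by the powers $v^{\otimes K}$. Indeed, for a basis $v_1,v_2,\ldots$ of $V$, the coefficients of $(\sum\alpha_iv_i)^{\otimes K}$, as a polynomial in the $\alpha_i$, are the orbit sums of the basis tensors. So our sum is a linear combination of tensors $\bigotimes_\ka v_\ka^{\otimes K_\ka}$ with $v_\ka\in V_\ka$, and \eqref{eq:diag} finishes the proof.
\end{proof}

\subsection{Removing the Matrix Units}
For $a=1,\ldots,r$ let $m_a=\nu$. If $\tilde A$ is a unital subalgebra of $M_n(F)$, we may take $m_a=\lfloor n/n_a\rfloor+1$ instead.

\begin{thm}\label{thm:units}
Let $g$ be an $S'$-witness of degree $k$, and let $L\ge1$ satisfy $(n_a+1)m_a\le L$ for $a=1,\ldots,r$. Then $A$ has an ordinary (or graded) identity which fails in $B$ and has degree at most $4\nu k^2L^2$. It involves only the arrows of $g$ and three further variables.
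\end{thm}
\begin{proof}
Let $x$ and $z_0$ be new even variables and, in the graded case, let $z_1$ be a new odd variable. We use one class $0$, and one class $(a,i)$ for each $1\le a\le r$ and $1\le i\le n_a$. We write $\square_\ka$ for a slot of class $\ka$, and filling it by $\psi$ means replacing it by $\psi(x)$.

Let $z_{ai}$ denote whichever of $z_0,z_1$ has the parity of $e^a_{i,i+1}$, with subscripts read modulo~$n_a$. Define
$$w_a=\square_{a1}\,z_{a1}\,\square_{a2}\,z_{a2}\cdots\square_{an_a}\,z_{an_a}\,\square_{a1},\qquad W_a=w_a^{m_a},\qquad W_0=\square_0.$$
These are all even. Form $G$ from $g$ by replacing each arrow $y$ from $a$ to $b$ by $W_ayW_b$, and now regard $y$ as an ordinary variable. Since $g$ is multihomogeneous, all monomials of $G$ have the same number of slots of each class. Their total number is $K\le2kL$.

Order the classes in any way, and let
$$\Phi=\prod_{\ka<\ka'}\ \prod_{i,j}\,(t_{\ka,i}-t_{\ka',j})^{2\nu},\qquad h=G[\Phi].$$
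Each $W_a$ has more slots than letters $z_0,z_1$. So the degree of $h$ is at most $\nu K(K-1)+K\le4\nu k^2L^2$.

We first show that $h$ is an identity of~$A$. Give the variables any values in $A$, so that $u_\ka=x$ for every~$\ka$. If $\mu$ assigns the same eigenvalue $\lm$ to two slots, with variables $t$ and $t'$, then $(t-\lm)^\nu$ and $(t'-\lm)^\nu$ vanish on the component~$\mu$. Hence so does $(t-t')^{2\nu}$. It follows that for a live $\mu$ the sets $\Sigma_\ka(\mu)$ are pairwise disjoint. By Lemma~\ref{lem:slot} it is enough to prove that $G(\psi)=0$ whenever there are pairwise orthogonal idempotents $P_\ka\in F[x]$ with $\psi_\ka(x)=\psi_\ka(x)P_\ka$.

Fix such a $\psi$, and keep the names $w_a$ and $W_a$ for the values of these expressions. Fix $a\ge1$. Cutting $w_a$ just before the slot of class $(a,i)$ gives
$$w_a=p_iq_i,\qquad p_i\in P_{a1}\tilde AP_{ai},\qquad q_i\in P_{ai}AP_{a1},$$
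where $p_1=P_{a1}$ and $q_1=w_a$. Both $p_i$ and $q_i$ have the parity of $e^a_{1i}$, and $p_iq_j=0$ for $i\ne j$.

Let $\ep_a$ be the sum of the spectral idempotents of $w_a$ for its non-zero eigenvalues, and let $\bar w_a$ be the inverse of $w_a\ep_a$ in $F[w_a]\ep_a$. Both are polynomials in $w_a$ without constant term. Define
$$\phi(e^a_{ij})=q_i\bar w_ap_j\in P_{ai}AP_{aj}.$$
Since $p_jq_l=\delta_{jl}w_a$ and $\bar w_aw_a\bar w_a=\bar w_a$, these elements multiply like matrix units. Those belonging to different values of $a$ annihilate each other. So $\phi$ is a homomorphism $S'\to A$, and $\phi(e_a)=\ep_a$.

We claim that $W_a\in\phi(e_a)\tilde A\phi(e_a)$ for every~$a$. For $a=0$ this holds because $P_0$ is orthogonal to all the $P_{ai}$. For $a\ge1$ we need $w_a^{m_a}=w_a^{m_a}\ep_a$, which is clear if $m_a=\nu$. If $\tilde A\subseteq M_n(F)$, then $w_a$ factors through each of $n_a$ orthogonal idempotents and so has rank at most $n/n_a$. Its nilpotent Jordan blocks therefore have size at most $\lfloor n/n_a\rfloor+1$. This proves the claim.

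Consequently each $W_ayW_b$ lies in $\phi(e_a)A\phi(e_b)$. So $G(\psi)$ is an evaluation of the $S'$-identity $g$, and it is zero.

It remains to show that $h$ fails in~$B$. Choose distinct scalars $\lm_\ka$ with $\lm_0=0$, and put $x=\sum\lm_{ai}e^a_{ii}$. Let $z_0$ be the sum of the even elements among the $e^a_{i,i+1}$, $a\ge1$, and let $z_1$ be the sum of the odd ones. Give the arrows values at which $g\ne0$.

An arrow from $a$ to $b$ has its value in $e_aBe_b$. When we multiply it by $W_a$ and $W_b$, the letters $z_{ai}$ carry us around the diagonal positions of the blocks $a$ and $b$, and each slot of class $\ka$ acts at the position where $x$ has eigenvalue~$\lm_\ka$. So the value of $h$ is the value of $g$ multiplied by the value of $\Phi$ at $t_{\ka,i}=\lm_\ka$. This is not zero.
\end{proof}

\subsection{Removing the Odd Units}
In the ungraded case $S=S'$. In the graded case we must also get rid of the elements~$c_a$.

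\begin{thm}\label{thm:odd}
If there is an $S$-witness $g$ of degree $k$, then there is an $S'$-witness of degree at most $9\nu k^2$. It involves only the arrows of $g$ and at most $r$ further arrows.
\end{thm}
\begin{proof}
For each queer $a$ take a new odd arrow $v_a$ from $a$ to~$a$. The classes are now the queer vertices. In each monomial of $g$, put a slot of class $a$ at every end of an arrow which lies at~$a$. There are at most $2k$ slots.

Each occurrence of $c_a$ is adjacent to a slot of class~$a$. Delete the $c_a$ and mark that slot, taking the one on the left if there are two. To fill a slot of class $a$ by $\psi$, replace it by the even part of $\psi(v_a)$ if it is unmarked, and by the odd part if it is marked. Call the result $G$, and let
$$\Phi=\prod_a\Bigl(\prod_i(1+t_{a,i})\prod_{i\le j}(t_{a,i}+t_{a,j})^{2\nu}\Bigr).$$
Then $G[\Phi]$ is a path polynomial without any $c_a$. Its degree is at most $3k+2\nu k(2k+1)\le9\nu k^2$.

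Take any evaluation in $A$, with homomorphism $\phi':S'\to A$. We apply Lemma~\ref{lem:slot} to the algebras $F[v_a]$, whose units are the $\phi'(e_a)$. As in the previous proof, $(t+t')^{2\nu}$ vanishes on a component which assigns opposite eigenvalues to $t$ and $t'$, and this includes the case $t=t'$ with eigenvalue zero. So it is enough to prove that $G(\psi)=0$ when each $\psi_a(v_a)$ lies in $F[v_a]P_a$, where $P_a$ is the spectral idempotent of a set $\Sigma$ with $\Sigma\cap-\Sigma=\emptyset$.

Let $\theta$ be the grading automorphism of~$A$. Since $\theta(v_a)=-v_a$, the idempotent $\theta(P_a)$ belongs to $-\Sigma$ and is orthogonal to~$P_a$. Hence
$$\eta_a=P_a+\theta(P_a)\quad\text{and}\quad\delta_a=P_a-\theta(P_a)$$
are an even idempotent and an odd element with $\delta_a^2=\eta_a$. The even and odd parts $\omega_a$ and $\omega_a'$ of $\psi_a(v_a)$ satisfy
$$\omega_a=\eta_a\omega_a\eta_a,\qquad\omega_a'=\omega_a\delta_a=\delta_a\omega_a.$$

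Define $\phi:S\to A$ to agree with $\phi'$ on the blocks which are not queer, and on the queer blocks let
$$\phi(e^a_{ij})=\phi'(e^a_{i1})\eta_a\phi'(e^a_{1j}),\qquad\phi(e^a_{ij}\otimes c)=\phi'(e^a_{i1})\delta_a\phi'(e^a_{1j}).$$
This is a homomorphism, and $\phi'(e_0)\in\phi(e_0)\tilde A\phi(e_0)$. Put $\omega_a=1$ if $a$ is not queer. Then $G(\psi)$ is the evaluation of $g$ under $\phi$ in which an arrow $y$ from $a$ to $b$ receives the value $\omega_ay\omega_b$. So $G(\psi)=0$, and $G[\Phi]$ is an $S'$-identity.

In $B$ take $v_a=c_a$, and give the other arrows values at which $g\ne0$. Since $t(1+t)\equiv1+t$ modulo $t^2-1$, the image $\overline\Phi$ is a non-zero multiple of the image of $\prod(1+t_{a,i})$. Filling the slots by $1+t$ puts $e_a$ in the unmarked ones and $c_a$ in the marked ones, which gives back~$g$. So $G[\Phi]\ne0$ at this evaluation, and one of its multihomogeneous components is the required witness.
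\end{proof}

\section{The Degree Bounds}
Over an infinite field, the identities of $A$ of a given multidegree are the solutions of a linear system obtained by substituting generic elements. They therefore commute with extension of scalars, and in proving Theorems~A and~B we may assume that $F$ is algebraically closed.

\subsection{Algebras of Matrices}
\begin{proof}[Proof of Theorem A]
Suppose that some identity of $A$ fails in~$B$. If some $n_a>n$, then by the Amitsur--Levitzki theorem the standard polynomial of degree $2n$ is such an identity. So assume that all $n_a\le n$.

Take $\tilde A=A+FI_n$ and $\nu=n$. With $m_a=\lfloor n/n_a\rfloor+1$ we have
$$(n_a+1)m_a\le n+\frac n{n_a}+n_a+1\le2n+2.$$
Lemma~\ref{lem:wit} gives a witness of degree $k\le s$. Theorem~\ref{thm:units} with $L=2n+2$ then gives an identity of $A$ which fails in $B$ and has degree at most $16s^2n(n+1)^2$.

For the last statement, the case $n=1$ is trivial. If $n\ge2$ and $B\subseteq M_n(F)$, then we may take $s=n-1$, and $16(n-1)^2n(n+1)^2\le16n^5$.
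\end{proof}

The dimension of $B$ plays no role, and so the theorem also applies to many infinite dimensional algebras.

\begin{cor}
Let $F$ have characteristic zero and let $A\subseteq M_n(F)$. Let $R$ be an algebra in which every element is algebraic of degree at most~$m$. If $R$ satisfies the identities of $A$ of degree at most $16m^4n(n+1)^2$, then it satisfies all of them.
\end{cor}
\begin{proof}
By Kaplansky's theorem~\cite{Kap}, each finitely generated subalgebra $B$ of $R$ is finite dimensional. Its radical $J$ satisfies the identity $x^m=0$, and so $J^{m^2}=0$ by Razmyslov's bound in the Nagata--Higman theorem~\cite{Ra74}. In characteristic zero the radical commutes with extension of scalars, so Theorem~A applies to $B$ with $s=m^2$.
\end{proof}

Because the bound does not depend on the characteristic, we can also compare different characteristics.

\begin{cor}
Let $A$ and $B$ be rings whose additive groups are free of finite rank. For all but finitely many primes $p$, and all infinite fields $F$ of characteristic $p$, we have $\Id(F\otimes A)\subseteq\Id(F\otimes B)$ if and only if $\Id(\bbq\otimes A)\subseteq\Id(\bbq\otimes B)$.
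\end{cor}
\begin{proof}
By Theorem~A there is a finite list of multidegrees, independent of the field, in which it suffices to check the inclusion. In each of them the inclusion says that two integer matrices have the same rank. These ranks are unchanged modulo almost all primes.
\end{proof}

\subsection{A Lower Bound}
\begin{thm}\label{thm:low}
For each $m\ge1$ there are subalgebras $A$ and $B$ of $M_{18m}(F)$ such that $B$ satisfies all the identities of $A$ of degree less than $m^2$, but does not satisfy all the identities of~$A$.
\end{thm}
\begin{proof}
Let $B$ consist of the upper triangular $2m\times2m$ matrices whose diagonal has the form $(\alpha,\beta,\ldots,\alpha,\beta)$.

For $1\le i,j\le2m$ with $i$ odd and $j$ even, let $C_{ij}$ be the chain of triples
$$\bigl(l,\ \operatorname{sgn}(l-i),\ \operatorname{sgn}(l-j)\bigr),\qquad l=1,\ldots,2m,$$
ordered by the level~$l$. Give the union of these chains the partial order which they generate. It has at most $18m$ points. Call a point starred if one of its two signs is zero. Along a chain with $2m$ points, each sign starts non-positive, ends non-negative, and cannot pass from $-1$ to $1$ in one step. So every such chain has a starred point at an odd level and another at an even level. Let $A$ consist of those elements of the incidence algebra of this poset whose diagonal entries at all starred points are equal.

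Consider the elements of $A$ whose off-diagonal entries are supported on $C_{ij}$. They form a subalgebra, which maps onto the algebra $U_{ij}$ of upper triangular $2m\times 2m$ matrices with equal $i^{th}$ and $j^{th}$ diagonal entries. So an identity $f$ of $A$ holds in every $U_{ij}$.

Suppose that $\deg f<m^2$, and substitute elements of $B$ into~$f$. In each of these elements replace the $l^{th}$ diagonal entry by $\alpha+(\beta-\alpha)t_l$. Every entry of $f$ becomes a polynomial in $t_1,\ldots,t_{2m}$ of degree less than $m^2$. It is divisible by each of the $m^2$ differences $t_i-t_j$ with $i$ odd and $j$ even, and so it is zero. Taking $t=(0,1,\ldots,0,1)$ shows that $f$ is an identity of~$B$.

On the other hand $S=F\times F$. Let $g=y_1\cdots y_{2m-1}$, where the arrows go alternately from $1$ to $2$ and from $2$ to~$1$. This has a non-zero evaluation in~$B$. In an evaluation in $A$ the arrows have zero diagonal, so $g$ is a sum over chains with $2m$ points. For a chain to contribute, $\phi(e_1)$ must have diagonal entry $1$ at its odd levels and $\phi(e_2)$ must have diagonal entry $1$ at its even levels. Both would then be $1$ at the starred points, contrary to $\phi(e_1)\phi(e_2)=0$. So $g$ is a witness, and Theorem~\ref{thm:units} gives an identity of $A$ which fails in~$B$.
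\end{proof}

\subsection{Grassmann Envelopes}
Now let $F$ have characteristic zero. Let $f=\sum\alpha_\pi x_{\pi(1)}\cdots x_{\pi(N)}$ be multilinear, and let $p\in\bbz_2^N$. Give $x_\ell$ the parity $p_\ell$, and multiply each $\alpha_\pi$ by the sign of the permutation which $\pi$ induces on the odd variables. We denote the resulting graded polynomial by~$f^p$. By the definition of the envelope,
\begin{equation}\label{eq:tw}
f\in\Id(E(A))\iff f^p\text{ is a graded identity of }A\text{ for every }p.
\end{equation}

We need one superalgebra whose graded identities encode all of these conditions at once. Let $\sigma,\tau\in M_2(F)$ satisfy $\sigma^2=\tau^2=1$ and $\sigma\tau=-\tau\sigma$. Define $\cA=\cA_0\oplus\cA_1$ by
$$\cA_q=\bigoplus_{p\in\bbz_2}A_p\otimes\sigma^p\tau^q\otimes E_{p+q}\ \subseteq\ A\otimes M_2(F)\otimes E.$$

\begin{lem}\label{lem:tw}
Let $f$ be multilinear of degree $N$ and let $q\in\bbz_2^N$. Then $f^q$ is a graded identity of $\cA$ if and only if $f\in\Id(E(A))$.
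\end{lem}
\begin{proof}
Elements $\zeta\in\sigma^p\tau^q\otimes E_{p+q}$ and $\zeta'\in\sigma^{p'}\tau^{q'}\otimes E_{p'+q'}$ commute up to the sign
$$(-1)^{pq'+qp'+(p+q)(p'+q')}=(-1)^{pp'+qq'}.$$
So if $a_\ell\in A_{p_\ell}$ and $a_\ell\otimes\zeta_\ell\in\cA_{q_\ell}$, then
$$f^q(a_1\otimes\zeta_1,\ldots,a_N\otimes\zeta_N)=f^p(a_1,\ldots,a_N)\otimes\zeta_1\cdots\zeta_N.$$
For each $p$ the $\zeta_\ell$ can be chosen with non-zero product. Now apply~\eqref{eq:tw}.
\end{proof}

Let $\dim A\le d$, put $m=2d+3$, and let $\cA'\subseteq\cA$ be defined in the same way using only $md$ Grassmann generators. This is a finite dimensional superalgebra.

\begin{lem}\label{lem:fin}
Every graded identity of $\cA'$ in at most $m$ variables holds in~$\cA$. Moreover, we may take $\nu=24d^3$ for $\cA'$.
\end{lem}
\begin{proof}
Fix a homogeneous basis $a_i$ of $A$, of parities~$p_i$. An element of $\cA_q$ has the form $\sum a_i\otimes\sigma^{p_i}\tau^q\otimes\xi_i$ with $\xi_i\in E_{p_i+q}$. So a substitution for $m$ variables involves at most $md$ coefficients~$\xi$. An identity of $\cA'$ vanishes when the odd coefficients are distinct Grassmann generators and the even ones are arbitrary scalars. Hence it also vanishes when the even ones are commuting indeterminates. Every substitution in $\cA$ is a homomorphic image of this one.

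For the second statement, embed $A\otimes M_2(F)$ in $M_{2d+2}(F)$. Given $u\in\cA'+F1$, let $\chi$ be the characteristic polynomial of its reduction modulo the Grassmann generators. Then $\chi(u)^{md+1}=0$, and $(2d+2)(md+1)\le24d^3$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that some identity of $E(A)$ fails in $E(B)$. We may take it to be a multilinear polynomial~$f$. By \eqref{eq:tw} some $f^q$ is not a graded identity of $B$, while by Lemma~\ref{lem:tw} it is a graded identity of~$\cA'$.

Apply section~2 to $\cA'$ and $B$, with $\nu=24d^3$. Lemma~\ref{lem:wit} gives an $S$-witness of degree at most~$d$. Theorem~\ref{thm:odd} gives an $S'$-witness of degree at most $9\nu d^2$, in at most $2d$ arrows. Since $n_a\le\sqrt d$, we may take $L=2\nu\sqrt d$ in Theorem~\ref{thm:units}. We obtain a graded identity $h$ of $\cA'$ which fails in $B$, involves at most $2d+3$ variables, and has degree at most
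$$4\nu(9\nu d^2)^2(2\nu\sqrt d)^2=1296\,\nu^5d^5\le(4d)^{20}.$$

By Lemma~\ref{lem:fin}, $h$ is a graded identity of~$\cA$. Linearizing, we get a multilinear graded identity of $\cA$, of no larger degree, which fails in~$B$. Write it as $f_1^{q_1}$. Then $f_1\in\Id(E(A))$ by Lemma~\ref{lem:tw}, and $f_1\notin\Id(E(B))$ by~\eqref{eq:tw}.
\end{proof}

\section{Deciding PI-Equivalence}
\subsection{The Upper Bound}
\begin{lem}\label{lem:up}
Both problems in Theorem~C are in PSPACE.
\end{lem}
\begin{proof}
Let $a_1,\ldots,a_d$ be the given basis of~$A$. For each $N$, form the matrix $M_A$ with rows indexed by the permutations $\pi$ of $\{1,\ldots,N\}$ and columns indexed by the tuples $(i_1,\ldots,i_N;j)$. Its entry is the $j^{th}$ coordinate of $a_{i_{\pi(1)}}\cdots a_{i_{\pi(N)}}$. For an envelope use a homogeneous basis and include the sign from~\eqref{eq:tw}. The left kernel of $M_A$ is the space of multilinear identities of degree~$N$. So the two algebras have the same such identities exactly when $M_A$, $M_B$ and $(M_A\mid M_B)$ have the same rank.

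By Theorems~A and~B we need only consider polynomially bounded~$N$. The matrices then have exponential size, and each entry can be computed in polynomial time. We may clear denominators. The rank of an integer matrix can be computed in space polylogarithmic in its size, by the parallel algorithm of~\cite{IMR} and the simulation of~\cite{Bo}. Recomputing the entries whenever they are needed gives an algorithm which uses polynomial space.
\end{proof}

\subsection{Nilpotent Algebras and Left Ideals}
Let $\mathfrak S_N$ be the symmetric group, and identify $\pi\in\mathfrak S_N$ with the word $x_{\pi(1)}\cdots x_{\pi(N)}$. Left multiplication in $\bbq\mathfrak S_N$ then renames the variables. We use the inner product in which the permutations are orthonormal.

Suppose that $u\in\bbq\mathfrak S_N$ is given by a branching program. This means a directed graph in $N+1$ layers, with a single vertex in the first layer and in the last. Each edge goes from one layer to the next and is labelled by a scalar multiple of a variable, and $u$ is the sum over all paths from the first layer to the last of the product of the labels. Let $X_\ell$ be the weighted adjacency matrix of the edges carrying $x_\ell$, and let $C_u$ be the algebra generated by $X_1,\ldots,X_N$. A basis of $C_u$ made of products of the generators can be found one degree at a time. So its structure constants can be computed in polynomial time.

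\begin{lem}\label{lem:Cu}
We have $C_u^{N+1}=0$, and the multilinear identities of $C_u$ of degree $N$ form the orthogonal complement of the left ideal $\bbq\mathfrak S_Nu$.
\end{lem}
\begin{proof}
The first statement is clear, and it shows that identities of degree $N$ need only be tested on the generators. A product of $N$ generators is a fixed matrix unit $e$ multiplied by the coefficient of the corresponding word in~$u$. So a multilinear $f$ vanishes if a generator is repeated, and $f(X_{\pi(1)},\ldots,X_{\pi(N)})=\langle f,\pi^{-1}u\rangle e$.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma~\ref{lem:up} it remains to prove hardness. It suffices to do this for ordinary algebras, since a purely even superalgebra has the same identities as its envelope.

Fix a deterministic one-tape Turing machine which runs in polynomial space. We may assume that its head moves at each step, and that it has a unique accepting configuration, from which there is no move. For a given input, encode the configurations as words of polynomial length $m$ over a fixed alphabet of $q$ letters, with one letter of the word recording the head and the state. Each step is an application of a rule $\rho\to\rho'$ which replaces two adjacent letters.

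Join two words by an edge if one is obtained from the other by a rule. The rules preserve the number of head letters, and a word with one head letter has at most one successor. So the property of leading to the accepting word $\omega$ is shared by the two ends of any edge. (This passage to undirected graphs is standard; see~\cite{LP}.) Regard the words as a basis of $(\bbq^q)^{\otimes m}$, and let $U$ be the span of the differences of adjacent words. Then the input is accepted if and only if $\alpha-\omega\in U$, where $\alpha$ is the initial word.

The group algebra $\bbq\mathfrak S_{q+1}$ has $M_q(\bbq)$ as a direct factor. So $M_q(\bbq)^{\otimes m}$ is a direct factor of $\bbq H$, where $H=(\mathfrak S_{q+1})^m\subseteq\mathfrak S_N$ and $N=m(q+1)$. For a vector $\beta$, let $R(\beta)$ be the square matrix with first row $\beta$ and all other rows zero. Let $v=R(\alpha-\omega)$, and let $u_1,\ldots,u_t$ be the elements
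$$1\otimes\cdots\otimes1\otimes R(\rho-\rho')\otimes1\otimes\cdots\otimes1,$$
one for each rule and each position. The rows of the $u_i$ span $U$. Hence $\alpha-\omega\in U$ if and only if $v\in\sum\bbq Hu_i$. The projection of $\bbq\mathfrak S_N$ onto $\bbq H$ commutes with right multiplication by $H$, so this is in turn equivalent to
\begin{equation}\label{eq:mem}
v\in\sum_i\bbq\mathfrak S_Nu_i.
\end{equation}

Each of $v,u_1,\ldots,u_t$ is a difference of two elementary tensors. An elementary tensor is a product of $m$ polynomials, each with at most $(q+1)!$ monomials. So these elements have branching programs which can be written down in polynomial time.

Let $T$ be the algebra of strictly upper triangular $N\times N$ matrices. It satisfies $T^N=0$ and has no identities of degree less than~$N$. Put
$$A=T\times C_{u_1}\times\cdots\times C_{u_t},\qquad B=A\times C_v.$$
Neither algebra has an identity of degree less than $N$, and both satisfy every multilinear polynomial of degree greater than~$N$. By Lemma~\ref{lem:Cu} they have the same multilinear identities of degree $N$ exactly when \eqref{eq:mem} holds. So $A$ and $B$ are PI-equivalent if and only if the input is accepted.
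\end{proof}

\end{document}
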